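\documentclass[a4paper,oneside,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\mc}{\mathcal}
\newcommand{\pt}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\ep}{\varepsilon}
\newcommand{\MB}{\mathrm{MB}}
\newcommand{\av}[1]{\langle #1\rangle}
\renewcommand{\div}{\operatorname{div}}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\osc}{osc}
\newcommand*\di{\mathop{}\!\mathrm{d}}

\title{The massless electron limit without thermalisation\\ for Vlasov-Poisson plasmas in $\RR^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

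\begin{abstract}
The Vlasov-Poisson system for ions rests on the assumption that electrons of negligible mass obey the Maxwell-Boltzmann law. Its known kinetic derivations rely on collisions that thermalise the electrons. We study the massless electron limit of the two-species system in $\RR^3$, with confined electrons, when such collisions are absent. We prove that the Maxwell-Boltzmann law generically gives the wrong ion dynamics, even for electrons that start in exact thermal equilibrium. We then derive the correct law, in which an action variable is conserved, for as long as the electrons see a single potential well. For the collisionless system with spherical symmetry we obtain the optimal rate $\sqrt{m_e/m_i}$. This holds for large ion data on every finite time interval if the electrons are hot enough. Without symmetry, we prove convergence in the presence of a weak elastic scattering. Both limit systems are globally well-posed.
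\end{abstract}

\section{Introduction}

The electrons in a plasma are much lighter than the ions. Kinetic models for the ions take advantage of this by replacing the electron dynamics with a law that expresses the electron density in terms of the electrostatic potential. This article is concerned with the question of which law is the correct one.

Our starting point is the two-species system, written on the time scale of the ions:
\begin{equation}\label{eq:VP}
(VP)_\ep:=\begin{cases}
\pt_t f+v\cdot\na_x f+E\cdot\na_v f=0,\\
\ep\,\pt_t F+\xi\cdot\na_x F-\na W\cdot\na_\xi F=\nu\,(\Pi F-F),\\
E=-\na U,\qquad W=H-\beta U,\qquad -\Delta U=\rho-n,\\
\rho=\int_{\RR^3} f\di v,\qquad n=\int_{\RR^3} F\di\xi .
\end{cases}
\end{equation}
Here $f(t,x,v)$ and $F(t,x,\xi)$ are probability densities on $\RR^3\times\RR^3$ describing the ions and the electrons. The parameter $\ep$ is proportional to $\sqrt{m_e/m_i}$, $\beta>0$ is the initial inverse temperature of the electrons, and $H$ is an external potential that confines them. The Poisson equation always means $U=G*(\rho-n)$, with $G=1/(4\pi|x|)$.

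The collisionless Vlasov-Poisson system is the case $\nu=0$. The operator $\Pi$ averages over the spheres $|\xi|=\mathrm{const}$, so that $\nu=\nu_\ep>0$ models elastic scattering off a heavy neutral background. This changes the direction of an electron, but not its energy.

The usual model for $\ep\to0$ is the Vlasov-Poisson system with massless electrons, in which $n$ follows the Maxwell-Boltzmann law:
\begin{equation}\label{eq:MB}
(VPME)_F:=\begin{cases}
\pt_t f+v\cdot\na_x f-\na U\cdot\na_v f=0,\\
-\Delta U=\rho-n,\qquad n=e^{\beta U-H}\big/\int_{\RR^3} e^{\beta U-H}\di x .
\end{cases}
\end{equation}
A rescaling of space and time reduces it to $\beta=1$. Global weak solutions were found by Bouchut \cite{Bouchut}. Griffin-Pickering and Iacobelli \cite{GPI} proved global existence and uniqueness of \emph{strong} solutions, that is, bounded solutions with bounded density $\rho$. See \cite{HKI,GPI-torus} for the periodic problem.

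The kinetic derivations of the Maxwell-Boltzmann law use a collision operator whose equilibria are Maxwellians. Fokker-Planck operators were treated by Bouchut and Dolbeault \cite{BD} and by Herda \cite{Herda}. Bardos, Golse, Nguyen and Sentis \cite{BGNS} considered Boltzmann and BGK operators under a regularity assumption, and Flynn and Guo \cite{FG} the Landau operator. In the last two works the limiting temperature depends on time. However, \eqref{eq:MB} is also used for plasmas in which electron-electron collisions are negligible on the ion time scale.

Physicists have long argued that a different law should hold in that regime, because a fast particle in a slowly varying well conserves its action and not its energy. This goes back at least to Gurevich \cite{Gurevich}. Closures based on the radial action appear in stellar dynamics \cite{Young}, and closures based on the enclosed phase volume in the study of expanding nanoplasmas \cite{Peano}. The idea that elastic scattering makes $F$ a function of the total energy is due to Bernstein and Holstein \cite{BH}. The adiabatic theorems of mechanics \cite{Kasuga,AKN} do not justify these closures, since they concern a prescribed, slowly varying potential. In \eqref{eq:VP} the potential is generated by the electrons themselves and can oscillate on their time scale. To our knowledge, the limit $\ep\to0$ in \eqref{eq:VP} has not previously been identified rigorously in either of the cases considered below.

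\subsection{Main Results}

Throughout, $H\in C^3(\RR^3)$ is non-negative and uniformly convex, with bounded second and third derivatives, and $f_0\in C^1_c(\RR^6)$ is a probability density. Let $\rho_0,U_0,n_0$ be associated with $f_0$ through the Poisson equation in \eqref{eq:MB}. We write $z=(x,\xi)$ and $h_W(z)=|\xi|^2/2+W(x)$. The electrons start in exact thermal equilibrium:
\begin{equation}\label{eq:F0}
F_0=Z^{-1}e^{-h_{W_0}},\qquad W_0=H-\beta U_0,\qquad Z=\int_{\RR^6} e^{-h_{W_0}}\di z .
\end{equation}

We consider two cases. In each of them phase space is divided into \emph{fibres}, which have a label $\ell$ and carry a measure $\mu_\ell$.

\medskip\noindent\textbf{Case I: no collisions.} Here $\nu=0$, $H$ is radial, and all distribution functions are invariant under simultaneous orthogonal transformations of position and velocity. Thus $F$ depends only on $r=|x|$, $p=x\cdot\xi/r$ and $\ell=|x\wedge\xi|$. The fibre with label $\ell>0$ is the half-plane $\{r>0,\ p\in\RR\}$, with $\di\mu_\ell=\di r\di p$. For such functions $\di z=8\pi^2\ell\di\mu_\ell\di\ell$.

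\medskip\noindent\textbf{Case II: no symmetry.} Here $\nu_\ep/\ep\to\infty$ and $\ep\nu_\ep\to0$. In particular, $\nu_\ep$ may tend to zero. There is only one fibre, namely $\RR^6$ with Lebesgue measure, and the label $\ell$ can be ignored.

\medskip
Let $W-H$ be bounded and continuous, and radial in Case I. The \emph{action} at energy $\lambda$ is
\[
a_W(\lambda,\ell):=\mu_\ell\{h_W<\lambda\}.
\]
Above the minimum of $h_W$ on the fibre, it increases continuously and strictly from $0$ to $\infty$. We denote its inverse by $\lambda_W(\cdot,\ell)$ and set
\begin{equation}\label{eq:FW}
F_W:=\Psi_W(h_W,\ell),\qquad \Psi_W(\lambda,\ell):=Z^{-1}\exp\big[-\lambda_{W_0}\big(a_W(\lambda,\ell),\ell\big)\big].
\end{equation}
In words, $F_W$ is the same function of the action and the label as $F_0$ is. The limit system is
\begin{equation}\label{eq:A}
(VPME)_A:=\begin{cases}
\pt_t f+v\cdot\na_x f+E\cdot\na_v f=0,\qquad f|_{t=0}=f_0,\\
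E=-\na U,\qquad W=H-\beta U,\qquad F=F_W,\\
-\Delta U=\rho-n,\qquad n=\int_{\RR^3}F\di\xi .
\end{cases}
\end{equation}
We say that $W$ is a \emph{single well on $[0,T]$} if there is $c>0$ such that, for every $t\in[0,T]$,
\begin{equation}\label{eq:well}
\begin{aligned}
&\pt_r^2W+\tfrac3r\,\pt_rW\ge c\quad\text{for a.e. }r>0 &&\text{in Case I},\\
&|\na W(t,x)|\ge c\,|x-x_t|\quad\text{for some $x_t$ and all $x$} &&\text{in Case II}.
\end{aligned}
\end{equation}
Both conditions are weaker than uniform convexity.

Let $\mc C$ be the set of $F\ge0$, symmetric in Case I, such that on almost every fibre
\begin{equation}\label{eq:C}
\int(F-k)_+\di\mu_\ell\le\int(F_0-k)_+\di\mu_\ell\quad\text{for all }k\ge0,\quad\text{with equality for }k=0 .
\end{equation}
This set is convex, closed in $L^1$ and bounded in $L^\infty$. The energy of \eqref{eq:VP} is
\[
\mc E[f,F]:=\frac12\int|v|^2f\di x\di v+\frac1\beta\int\Big(\frac{|\xi|^2}2+H\Big)F\di z+\frac12\int|E|^2\di x .
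\]
An \emph{admissible solution} of \eqref{eq:VP} is a weakly continuous pair of probability densities $(f^\ep,F^\ep)$, symmetric in Case I, that solves \eqref{eq:VP} in distributions with datum $(f_0,F_0)$ and satisfies, for all $t\ge0$,
\begin{equation}\label{eq:adm}
\begin{gathered}
\|f^\ep(t)\|_\infty\le\|f_0\|_\infty,\qquad F^\ep(t)\in\mc C,\qquad \mc E[f^\ep(t),F^\ep(t)]\le\mc E[f_0,F_0],\\
2\nu\int_0^t\|F^\ep-\Pi F^\ep\|_2^2\di s\le\ep\|F_0\|_2^2 .
\end{gathered}
\end{equation}
The usual construction of weak solutions provides global admissible solutions (Appendix~\ref{app}).

\begin{thm}[Massless electron limit]\label{thm:main}
Consider Case I or Case II.
\begin{enumerate}[(i)]
\item For every $\beta>0$, system \eqref{eq:A} has a unique global strong solution.
\item Suppose that its potential $W$ is a single well on $[0,T]$. For any admissible solutions of \eqref{eq:VP}, set
\[
d_\ep:=\sup_{t\in[0,T]}\Big(\|f^\ep-f\|_{L^1}+\|(1+|\xi|)(F^\ep-F)\|_{L^1}+\|E^\ep-E\|_{L^2}\Big).
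\]
Then $d_\ep\le C_T\,\ep$ in Case I, and $d_\ep\to0$ as $\ep\to0$ in Case II.
\item In Case I there is $\beta_0=\beta_0(f_0,H)>0$ such that, if $\beta\le\beta_0$, the hypothesis of (ii) holds for every $T>0$. In Case II it holds for any given $T$ if $\beta\le\beta_0(f_0,H,T)$. In both cases and for any $\beta$, it holds for some $T>0$ if $W_0$ satisfies \eqref{eq:well}.
\end{enumerate}
\end{thm}

The second result needs no symmetry, no assumption on the shape of the potential and no condition on $\nu_\ep$. In it, admissibility refers to the single fibre $\RR^6$. This covers the solutions of Case I too, as one sees by integrating \eqref{eq:C} in $\ell$.

\begin{thm}[Failure of the Maxwell-Boltzmann law]\label{thm:fail}
Let $\nu_\ep\ge0$ be arbitrary, let $(f^\ep,F^\ep)$ be admissible solutions, and let $f^\MB$ be the strong solution of \eqref{eq:MB} with datum $f_0$. Let $\mc M$ be the set of times $t>0$ at which $f^\ep(t)\rightharpoonup f^\MB(t)$ along some sequence $\ep\to0$.
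\begin{enumerate}[(i)]
\item If $t\in\mc M$, then $n^\MB(t)$ is equimeasurable with $n_0$.
\item There is $\phi\in C^1(\RR^3)$, depending only on $\rho_0$, $H$ and $\beta$, such that $\mc M$ is disjoint from some interval $(0,t_0)$ whenever
\begin{equation}\label{eq:generic}
\int v\cdot\na\phi(x)\,f_0\di x\di v\ne0 .
\end{equation}
If $n_0$ is not locally constant on $\{\rho_0>0\}$, for instance if $W_0$ satisfies \eqref{eq:well}, then \eqref{eq:generic} holds for an open dense set of data with density $\rho_0$.
\item If $H$ and $f_0$ are spherically symmetric and $\beta\le\beta_0(f_0,H)$, then $t\in\mc M$ implies $\rho^\MB(t)=\rho_0$.
\end{enumerate}
\end{thm}

\begin{remark}
The rate in Case I is optimal. Since $F$ is even in $\xi$, we have $\ep\pt_tn^\ep+\div_x\int\xi(F^\ep-F)\di\xi=0$. Hence $d_\ep=o(\ep)$ forces $n$ to be independent of time.
\end{remark}

\begin{remark}
Condition \eqref{eq:well} concerns only the limit solution, and $\beta$ stays fixed as $\ep\to0$. Theorem~\ref{thm:main} does not cover potentials with several wells, where electrons cross separatrices, nor the case $\nu=0$ without symmetry, where the electron orbits need be neither integrable nor ergodic. In those situations we prove only Theorem~\ref{thm:fail}.
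\end{remark}

\subsection{Strategy}

\subsubsection{Analysis of the Electron Law}

The state $F_W$ has the least energy in the potential $W$ among all elements of $\mc C$. This is Gardner's restacking principle \cite{Gardner}. Rearrangements with respect to the microscopic energy, with or without fixed angular momentum, were developed by Lemou, M\'ehats and Rapha\"el \cite{LMR1,LMR2} to prove the stability of steady galaxies. In Section~\ref{sec:field} we use this principle to solve the Poisson equation in \eqref{eq:A}. The resulting estimates allow us, in Section~\ref{sec:wp}, to follow the approach of \cite{GPI}, which builds on Lions and Perthame \cite{LP} and Loeper \cite{Loeper}.

\subsubsection{The Limit $\ep\to0$}

We use a modulated energy $Q$, in the spirit of Brenier \cite{Brenier}. It is coercive because $F^\ep$ stays in $\mc C$, and the terms of order $1/\ep$ cancel in its evolution. What remains is the work done by the moving well. This term is linear in the error, so that a direct estimate gives only $Q'\lesssim\sqrt Q$, which does not propagate smallness.

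We split $\pt_tU$ into its average over the level sets of $(h_W,\ell)$ and a fluctuation. The contribution of the average turns out to be quadratic in the error, again by the restacking principle. For the fluctuation, the fast equation shows that a suitable combination of the errors in $F$ and $U$ is constant along the electron orbits up to a quadratic term. We then invert the transport operator, using a Lipschitz corrector in Case I and a weighted Poincar\'e inequality on each energy shell in Case II. These tools are built in Section~\ref{sec:avg} and applied in Section~\ref{sec:conv}. No regularity of the two-species solution is needed.

Theorem~\ref{thm:fail} is proved in Section~\ref{sec:fail} by comparing the conservation laws of \eqref{eq:VP} and \eqref{eq:MB}.

\subsection{Proof of the Main Result}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Parts (i) and (iii) are Propositions~\ref{prop:wp} and~\ref{prop:well}. By Lemma~\ref{lem:coercive}, the modulated energy satisfies $d_\ep^2\le C\sup_{[0,T]}Q$. By Proposition~\ref{prop:conv}, this supremum is $O(\ep^2)$ in Case I and tends to zero in Case II. This gives (ii).
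\end{proof}

\subsection{Energy Functionals}

Let $\|\sigma\|_{-1}:=\|\na G*\sigma\|_2$, and write $\mc E[f,F]=\frac12\int|v|^2f+\mc V[\rho,F]$. Expanding the field energy gives, for any two states of finite energy,
\begin{equation}\label{eq:expand}
\mc V[\tilde\rho,\tilde F]-\mc V[\rho,F]=\int U(\tilde\rho-\rho)\di x+\frac1\beta\int h_W(\tilde F-F)\di z+\frac12\|\tilde E-E\|_2^2 ,
\end{equation}
where $U$ and $W$ are the potentials of $(\rho,F)$.

Let $S[F]:=\int F\log F\di z$. Suppose that $F$ is the Maxwell-Boltzmann state $M_W:=e^{-h_W}/\int e^{-h_W}$. Then \eqref{eq:expand} also holds for $\mc V+\beta^{-1}S$, with $\int h_W(\tilde F-F)$ replaced by the relative entropy $\int\tilde F\log(\tilde F/M_W)\ge0$.

Finally, since $(s\log s)''=1/s$, every $F\in\mc C$ with finite second moments satisfies
\begin{equation}\label{eq:entropy}
S[F_0]-S[F]=\int_0^\infty\Big(\int(F_0-k)_+\di z-\int(F-k)_+\di z\Big)\frac{\di k}k\ge0 .
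\end{equation}

\paragraph{Notation.} We write $\|\cdot\|_p$ for the $L^p$ norm and $j=\int vf\di v$. Constants in $\lesssim$ and $\asymp$ may depend on $f_0,H,\beta,T$ and on $c$ in \eqref{eq:well}, but never on $\ep$ or $\nu$. We often use that $G*\sigma$ is bounded and continuous for $\sigma\in L^1\cap L^{5/3}$, and that
\begin{equation}\label{eq:interp}
\Big\|\int k\di\xi\Big\|_p^p\lesssim\int(1+|\xi|^2)\,k\di z\qquad\text{if }0\le k\lesssim1,\quad 1\le p\le\tfrac53 .
\end{equation}

\section{Electric Field Estimates}\label{sec:field}

\subsection{Rearrangements}

On each fibre, $a_W(h_W,\ell)$ maps $\mu_\ell$ to Lebesgue measure on $(0,\infty)$. Hence $F_W$ is equimeasurable with $F_0$ on each fibre, and $F_W\in\mc C$. Comparing sublevel sets gives $|\lambda_W-\lambda_{W_0}|\le\|W-W_0\|_\infty$, and therefore
\begin{equation}\label{eq:gauss}
|\log F_W-\log F_0|\le2\|W-W_0\|_\infty .
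\end{equation}

\begin{lem}\label{lem:bath}
Let $F\in\mc C$ have finite second moments. Let $\varphi(\lambda,\ell)$ be continuous and non-decreasing in $\lambda$, with $|\varphi(h_W,\ell)|\lesssim1+|z|^2$. Then
\[
\int\varphi(h_W,\ell)\,(F-F_W)\di z\ge0 .
\]
If equality holds for $\varphi=\lambda$, then $F=F_W$.
\end{lem}

\begin{proof}
Fix a fibre on which \eqref{eq:C} holds, and let $k=\Psi_W(\lambda,\ell)$. Since $\Psi_W$ decreases in $\lambda$,
\[
\int_{h_W<\lambda}(F-k)\di\mu_\ell\le\int(F-k)_+\di\mu_\ell\le\int(F_W-k)_+\di\mu_\ell=\int_{h_W<\lambda}(F_W-k)\di\mu_\ell .
\]
The masses on the fibre agree, so $\int_{h_W>\lambda}(F-F_W)\di\mu_\ell\ge0$. We integrate this against the measure $\pt_\lambda\varphi$, and then in $\ell$.

If equality holds for $\varphi=\lambda$, then for almost every $(\lambda,\ell)$ we have $F\ge k$ on $\{h_W<\lambda\}$ and $F\le k$ on $\{h_W>\lambda\}$. As $\Psi_W$ is continuous in $\lambda$, this gives $F=F_W$.
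\end{proof}

\subsection{Existence and Stability}

\begin{prop}\label{prop:field}
Let $\rho\in L^{5/3}$ be a probability density, radial in Case I. The Poisson equation in \eqref{eq:A} has a unique bounded continuous solution $U$. For this equation, and also for the Poisson equation in \eqref{eq:MB},
\begin{equation}\label{eq:bounds}
\|U\|_\infty\le C,\qquad F\le Ce^{-|\xi|^2/2-H},\qquad n\le Ce^{-H},
\end{equation}
where $F$ denotes $F_W$ or $M_W$ respectively. The constant depends on $\rho$ only through $\|\rho\|_{5/3}$, and is uniform for $\beta\le1$. The fields of two densities satisfy
\begin{equation}\label{eq:stab}
\|\tilde E-E\|_2\le\|\tilde\rho-\rho\|_{-1}.
\end{equation}
\end{prop}

\begin{proof}
We begin with \eqref{eq:MB}, whose Poisson equation is solved in \cite[Section 2]{GPI}. We have $-G*n\le U\le G*\rho\le C$. With $g=e^{-H}/\int e^{-H}$, Jensen's inequality gives
\[
\int ge^{\beta U}\di x\ge\exp\big(-\beta\|G*g\|_\infty\big).
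\]
Hence $n\le Ce^{-H}$, and \eqref{eq:bounds} follows. In particular it holds for $U_0$ and $F_0$.

For \eqref{eq:A}, we minimise the convex, lower semicontinuous functional $\mc V[\rho,\cdot]$ over $\mc C$. Its sublevel sets are tight and bounded in $L^\infty$, hence weakly compact in $L^1$, so there is a minimiser $F$. Comparison with $F_0$ bounds $\int|\xi|^2F$, uniformly for $\beta\le1$. By \eqref{eq:interp}, the potential $U=G*(\rho-n)$ is continuous and $\|U\|_\infty\le C$. Taking $\tilde F=F+s(F_W-F)$ in \eqref{eq:expand} and letting $s\downarrow0$, we find $\int h_W(F_W-F)\ge0$. Lemma~\ref{lem:bath} yields $F=F_W$, and \eqref{eq:gauss} gives the remaining bounds.

Now take any two solutions. Two applications of Lemma~\ref{lem:bath} give $\int(\tilde W-W)(F_{\tilde W}-F_W)\le0$, that is, $\int(\tilde U-U)(\tilde n-n)\ge0$. For \eqref{eq:MB} the same inequality follows from $(\log\tilde n-\log n)(\tilde n-n)\ge0$. Thus
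\[
\|\tilde E-E\|_2^2\le\int(\tilde U-U)(\tilde\rho-\rho)\di x\le\|\tilde E-E\|_2\,\|\tilde\rho-\rho\|_{-1}.
\]
This proves \eqref{eq:stab} and uniqueness.
\end{proof}

\begin{lem}\label{lem:sup}
In the setting of \eqref{eq:stab}, suppose that $\|\tilde n-n\|_\infty\lesssim\|\tilde U-U\|_\infty$. Then
\[
\|\tilde U-U\|_\infty\lesssim\|\tilde\rho-\rho\|_{-1}+\|\tilde\rho-\rho\|_\infty .
\]
\end{lem}

\begin{proof}
Apply the interior estimate $\|u\|_\infty\le C\eta^2\|\Delta u\|_\infty+C\eta^{-1/2}\|u\|_6$ to $u=\tilde U-U$, with $\eta$ small. Then use Sobolev's inequality and \eqref{eq:stab}.
\end{proof}

\section{Global Well-posedness}\label{sec:wp}

\begin{lem}\label{lem:energy}
Compactly supported strong solutions of \eqref{eq:A} conserve $\mc E[f,F_W]$. Those of \eqref{eq:MB} conserve $\mc E[f,M_W]+\beta^{-1}S[M_W]$. In both cases
\[
\int|v|^2f(t)\di x\di v\le\int|v|^2f_0\di x\di v+4\|U_0\|_\infty .
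\]
\end{lem}

\begin{proof}
Let $\mc V_*(\rho)$ denote $\mc V[\rho,F_W]$, respectively $\mc V[\rho,M_W]+\beta^{-1}S[M_W]$. By \eqref{eq:expand} and Lemma~\ref{lem:bath}, respectively the positivity of the relative entropy, this is a minimum over the electron state. Moreover,
\[
0\le\mc V_*(\tilde\rho)-\mc V_*(\rho)-\int U(\tilde\rho-\rho)\di x\le\frac12\|\tilde\rho-\rho\|_{-1}^2 ,
\]
where the upper bound uses the electron state of $\rho$ as a competitor for $\tilde\rho$. Since $\pt_t\rho=-\div j$, the curve $\rho(t)$ is Lipschitz for $\|\cdot\|_{-1}$. Hence $\frac{\di}{\di t}\mc V_*(\rho)=-\int E\cdot j$, which cancels the derivative of the kinetic energy. The last claim follows from the lower bound with $\rho=\rho_0$ and $\tilde\rho=\rho(t)$.
\end{proof}

We use two known results on the Vlasov equation with field $E=-\na G*\rho+\widehat E$.
\begin{enumerate}[(a)]
\item Suppose that the kinetic energy and $\|\widehat E\|_{L^{3/2,\infty}\cap L^\infty}$ are bounded on a finite interval $[0,T)$. Then the velocity moments and $\|E\|_\infty$ are bounded there, in terms of these bounds, $T$ and $f_0$. This is the estimate of \cite{LP} in the form of \cite[Proposition 4.1 and Appendix A]{GPI}, whose proof uses no other property of $\widehat E$.
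\item Two strong solutions with the same datum coincide if their fields are uniformly log-Lipschitz and $\|E_1-E_2\|_2\lesssim\|\rho_1-\rho_2\|_{-1}$. This is the argument of \cite{Loeper}; see \cite[Section 3]{GPI}.
\end{enumerate}

\begin{prop}\label{prop:wp}
System \eqref{eq:A} has a unique global strong solution, and \eqref{eq:bounds} holds uniformly in $t\ge0$. On each interval $[0,T]$, $f$ is compactly supported and Lipschitz, and $\na U$ and $\na^2U$ are bounded. In Case II, $\na^2U$ is also log-Lipschitz in $x$. All these bounds are uniform for $\beta\le1$, and they hold for \eqref{eq:MB} as well.
\end{prop}

\begin{proof}
Consider curves of probability densities on $[0,\tau]$ that are bounded by $L$, supported in $\{|x|\le L\}$, $L$-Lipschitz for $\|\cdot\|_{-1}$, and radial in Case I. They form a convex set, compact for the norm $\sup_t\|\cdot\|_{-1}$. By Proposition~\ref{prop:field}, each such curve defines a bounded log-Lipschitz field. Transporting $f_0$ by this field produces a new curve. For $L$ large and $\tau$ small, this map preserves the set, and it is continuous by \eqref{eq:stab}. Schauder's theorem gives a local solution, which can be continued while its support stays bounded.

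Lemma~\ref{lem:energy} and \eqref{eq:interp} bound $\|\rho\|_{5/3}$, so \eqref{eq:bounds} holds uniformly in time. Therefore (a) applies with $\widehat E=\na G*n$, and the solution is global. Uniqueness follows from (b), \eqref{eq:bounds} and \eqref{eq:stab}.

In Case I, $U$ is radial with bounded Laplacian, so $\na^2U$ is bounded and $f$ is Lipschitz. In Case II, and for \eqref{eq:MB}, we have $F=\Psi(h_W)$ with $\Psi(\lambda)\lesssim e^{-\lambda}$. Thus
\[
n=4\pi\sqrt2\int\Psi(\lambda)\,(\lambda-W)_+^{1/2}\di\lambda,\qquad|\na n|\lesssim(1+|x|)e^{-H}.
\]
The flow of a log-Lipschitz field is H\"older continuous, and hence so is $\rho$. Schauder estimates then bound $\na^2U$, so $f$ is Lipschitz. Finally $\na(\rho-n)\in L^1\cap L^\infty$, which makes $\na^2U$ log-Lipschitz.
\end{proof}

\begin{prop}\label{prop:well}
The assertions of Theorem~\ref{thm:main}(iii) hold.
\end{prop}

\begin{proof}
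In Case I, for all $t\ge0$ and all sufficiently small $\beta$,
\begin{equation}\label{eq:subharm}
\Delta W=\Delta H+\beta(\rho-n)\ge\Delta H-C\beta\ge c>0 .
\end{equation}
Hence $\pt_rW>0$ for $r>0$, and $\pt_r^2W+3\pt_rW/r=\Delta W+\pt_rW/r\ge c$. In Case II we have $\na^2W\ge\na^2H-C_T\beta$, so $W$ is uniformly convex for small $\beta$.

For the last assertion, \eqref{eq:gauss} and Lemma~\ref{lem:sup} give $\|U(t)-U_0\|_\infty+\|\Delta(U(t)-U_0)\|_\infty\lesssim t$. Thus $U(t)\to U_0$ in $W^{2,\infty}$ as $t\to0$, by radial symmetry in Case I and by interpolation in Case II. Both conditions in \eqref{eq:well} are stable under such perturbations.
\end{proof}

\section{Averaging Estimates}\label{sec:avg}

In this section and the next, $(f,F,U)$ is the solution of \eqref{eq:A}, and $W$ is a single well on $[0,T]$. We write $h=h_W$, $a=a_W$, $\Psi=\Psi_W$, and
\[
\Psi':=(\pt_\lambda\Psi)(h,\ell),\qquad\psi:=-\pt_tU,\qquad\mc T:=\xi\cdot\na_x-\na W\cdot\na_\xi .
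\]
The average of a function $\varphi(x)$, radial in Case I, over a level set of $(h,\ell)$ is
\[
\av\varphi(\lambda,\ell):=\frac1{\pt_\lambda a}\,\pt_\lambda\int_{h<\lambda}\varphi\di\mu_\ell .
\]
We also regard it as a function of $z$, by setting $\lambda=h(z)$.

\subsection{Regularity in Time}

\begin{lem}\label{lem:dos}
We have $-\pt_\lambda\log\Psi\asymp1$ above the minimum of $h$ on each fibre.
\end{lem}

\begin{proof}
By \eqref{eq:FW}, this quantity is the ratio of $\pt_\lambda a_W$ to $\pt_\lambda a_{W_0}$, taken at the same value of the action. It is therefore enough to prove that $\pt_\lambda a\asymp1$ in Case I and $\pt_\lambda a\asymp a^{2/3}$ in Case II.

\emph{Case I.} By \eqref{eq:well}, $r^3\pt_rW$ is strictly increasing, so $W_\ell:=W+\ell^2/(2r^2)$ has exactly one critical point. Each level set of $h$ in a fibre is thus a single closed orbit, and $\pt_\lambda a$ is its period $P$.

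Freeze $t$ and let $X(\tau)$ solve $X''=-\na W(t,X)$ with $(X,X')(0)=z$. Then $s:=|X|^2$ satisfies
\begin{equation}\label{eq:osc}
s''=4h-b(s),\qquad b(r^2):=4W+2r\pt_rW,\qquad b'=\pt_r^2W+\tfrac3r\pt_rW\asymp1 .
\end{equation}
This is a one-dimensional oscillator whose restoring force is comparable to the displacement from equilibrium. By conservation of its energy, a non-constant solution satisfies
\begin{equation}\label{eq:osc2}
P\asymp1,\qquad|s'(\tau)|+|s''(\tau)|\asymp\osc s\quad\text{for all }\tau .
\end{equation}

\emph{Case II.} The point $x_t$ must be the minimum point of $W$. Since $\na^2W$ is bounded, $|\na W|^2\lesssim W-\min W\lesssim|x-x_t|^2$. Together with \eqref{eq:well}, this gives
\begin{equation}\label{eq:quad}
|\na W|^2\asymp W-\min W\asymp|x-x_t|^2 .
\end{equation}
Set
\begin{equation}\label{eq:Rw}
R:=(\lambda-\min W)^{1/2},\qquad w(x,\lambda):=(\lambda-W(x))_+^{1/2}.
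\end{equation}
Then $a\asymp\int w^3\di x\asymp R^6$ and $\pt_\lambda a\asymp\int w\di x\asymp R^4$.
\end{proof}

\begin{lem}\label{lem:time}
The functions $U$, $\na U$, $\Delta U$ and $\log F$ are Lipschitz in $t$, uniformly in the other variables. Moreover $|\Delta\psi|\lesssim e^{-H}$, and almost everywhere
\begin{equation}\label{eq:dtF}
\pt_tF=\beta\Psi'\,(\psi-\av\psi).
\end{equation}
\end{lem}

\begin{proof}
Let $\tilde W=W(\tilde t)$, $W=W(t)$ and $\eta=\|\tilde W-W\|_\infty$. Then
\[
a_W(h_W-2\eta,\ell)\le a_{\tilde W}(h_{\tilde W},\ell)\le a_W(h_W+2\eta,\ell).
\]
By Lemma~\ref{lem:dos}, $|\log F_{\tilde W}-\log F_W|\lesssim\eta$, and so $|\tilde n-n|\lesssim\eta e^{-H}$. Lemma~\ref{lem:sup} now gives $\eta\lesssim|\tilde t-t|$. This proves the Lipschitz bounds and the bound on $\Delta\psi$.

In particular, $U$ is Lipschitz with values in the Hilbert space $\dot H^1\cap\dot H^2\subset L^\infty$. For almost every $t$ we therefore have $W(t+\tau)=W(t)+\tau\beta\psi+o(\tau)$ uniformly in $x$. By the coarea formula, $(\tau,\lambda)\mapsto a_{W+\tau\beta\psi}(\lambda,\ell)$ is $C^1$ near $\tau=0$ and any regular value of $h$, with $\pt_\tau a=-\beta\av\psi\pt_\lambda a$ at $\tau=0$. The remainder $o(\tau)$ is absorbed by a shift of $\lambda$, as above. Hence the time derivative of $a(h,\ell)$ is $\beta(\psi-\av\psi)\pt_\lambda a$, and \eqref{eq:dtF} follows from the chain rule.
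\end{proof}

\subsection{Case I: the Corrector}

With $X$ as in \eqref{eq:osc}, let $r(\tau)=|X(\tau)|$ and $A(t,z):=\max r-\min r$. Where $A>0$, $\av\varphi$ is the time average of $\varphi(X)$ over a radial period, and we define
\[
\chi[\varphi](t,z):=\frac1P\int_0^P\tau\,\big(\varphi(X(\tau))-\av\varphi\big)\di\tau .
\]
Where $A=0$ we set $\chi[\varphi]=0$ and $\av\varphi=\varphi$. Differentiating along the flow gives
\begin{equation}\label{eq:cohom}
\mc T\chi[\varphi]=\varphi-\av\varphi .
\end{equation}
Below, $\Lip$ denotes the pointwise Lipschitz constant in $(t,z)$, that is, the upper limit of the difference quotients.

\begin{lem}\label{lem:orbit}
Consider an orbit with $A>0$. Let $\varphi$ be radial, independent of $t$ and $C^1$ near the orbit, and let $\Lambda$ be the maximum of $|\pt_r\varphi|$ on the orbit. Then
\begin{equation}\label{eq:lip}
\Lip P\lesssim A^{-1},\qquad|\varphi-\av\varphi|+|\chi[\varphi]|\lesssim\Lambda A,\qquad\Lip\av\varphi+\Lip\chi[\varphi]\lesssim\Lambda .
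\end{equation}
If $\ell>0$, then also
\begin{equation}\label{eq:dlambda}
a\asymp A^2,\qquad|\pt_\lambda P|\lesssim A^{-2},\qquad|\pt_\lambda\av\varphi|\lesssim\Lambda A^{-1}.
\end{equation}
If $\varphi\in C^1(\RR^3)$ has bounded gradient, then $\chi[\varphi]$ is Lipschitz on $[0,T]\times\RR^6$, with constant $C\|\na\varphi\|_\infty$.
\end{lem}

\begin{proof}
Let $r_+=\max r$, so that $\osc s\asymp r_+A$. By \eqref{eq:osc2}, $|X'|^2=s''/2+r\pt_rW\lesssim r_+^2$. Since $\na W$ is Lipschitz in $(t,x)$, the pair $(X,X')(\tau)$ is uniformly Lipschitz in $(t,z)$ for bounded $\tau$. Hence $A$ is Lipschitz, and $\sigma:=(s,s')=(|X|^2,2X\cdot X')$ satisfies $\Lip\sigma(\tau)\lesssim r_+$.

The period is continuous on $\{A>0\}$ and satisfies $\sigma(P)=\sigma(0)$. We compare this identity at two nearby points $(t,z)$. Since $|\sigma'|\asymp r_+A$ by \eqref{eq:osc2}, we obtain $r_+A\Lip P\lesssim r_+$.

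After subtracting a constant, we may assume that $|\varphi|\le\Lambda A$ on the orbit. In the integrals defining $\av\varphi$ and $\chi[\varphi]$, the variation of $P$ then contributes at most $C\Lambda A\Lip P$, and the variation of $X$ at most $C\Lambda$. This proves \eqref{eq:lip}. At points where $A=0$, the bound $|\chi[\varphi]|\lesssim A\|\na\varphi\|_\infty$ controls $\Lip\chi[\varphi]$. This gives the final assertion.

Next we show that $\max|r'|\asymp A$. The lower bound follows from $\int_0^P|r'|\di\tau=2A$. For the upper bound, if $A\ge r_+/2$ we use $|r'|\le|X'|\lesssim r_+$. Otherwise $r\asymp r_+$, and $|r'|=|s'|/(2r)\lesssim A$. It follows that $a=\int_0^P|r'|^2\di\tau\asymp A^2$.

Finally, choose a point of the orbit where $|p|\asymp A$, and vary $p$ with $r$ and $\ell$ fixed. For any function $k(\lambda,\ell)$ this gives $|\pt_\lambda k|\lesssim A^{-1}\Lip k$, which completes \eqref{eq:dlambda}.
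\end{proof}

\begin{prop}\label{prop:I}
In Case I, $|\pt_\lambda\av\psi|\lesssim1$. Moreover there is a bounded Lipschitz function $\chi$ on $[0,T]\times\RR^6$ such that $\mc T\chi=\psi-\av\psi$.
\end{prop}

\begin{proof}
\emph{Step 1: the average.} Since $\psi$ is radial and $|\Delta\psi|\lesssim e^{-H}$,
\[
|\psi|+|\pt_r^2\psi|\lesssim1,\qquad|\pt_r\psi|\lesssim\min(r,1).
\]
If $A\ge r_+/2$, the claim follows at once from \eqref{eq:dlambda}.

Suppose that $A<r_+/2$. Let $r_0$ be the minimum point of $W_\ell$, so that $r\asymp r_0$ and $|r-r_0|\le A$ on the orbit. We have
\[
n(r)=\frac{2\pi}{r^2}\iint\Psi\big(\tfrac12p^2+W_\ell(r),\ell\big)\,\ell\di\ell\di p .
\]
By Lemma~\ref{lem:dos} and \eqref{eq:bounds}, $|\pt_rn|\lesssim1+1/r$. The Poisson equation then gives $|\pt_r^3W|\lesssim1+1/r$. As $\ell^2=r_0^3\pt_rW(r_0)\lesssim r_0^4$, we deduce that $|\pt_r^3W_\ell|\lesssim1+1/r_0$ on the orbit. Also $\pt_r^2W_\ell(r_0)\ge c$, by \eqref{eq:well}. Define
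\[
\varphi:=\psi-\frac{\pt_r\psi(r_0)}{\pt_r^2W_\ell(r_0)}\,\pt_rW_\ell .
\]
On every orbit of this fibre, $\pt_rW_\ell=-r''$ has zero average, so $\av\varphi=\av\psi$ there. Furthermore $\pt_r\varphi(r_0)=0$ and $|\pt_r^2\varphi|\lesssim1+\min(r_0,1)(1+1/r_0)\lesssim1$. Hence $\Lambda\lesssim A$, and \eqref{eq:dlambda} proves the claim.

\emph{Step 2: the response operator.} For radial $\varphi$, let
\[
\mc N_t\varphi:=-\beta\int\Psi'\,(\varphi-\av\varphi)\di\xi .
\]
Then $\int\varphi\,\mc N_t\varphi\di x=\beta\int|\Psi'|(\varphi-\av\varphi)^2\di z\ge0$ and $|\mc N_t\varphi|\lesssim\|\varphi\|_\infty e^{-H}$. We claim that
\begin{equation}\label{eq:Nlip}
|(\mc N_{\tilde t}-\mc N_t)\varphi|\lesssim|\tilde t-t|\,\|\varphi\|_{C^1}\,e^{-H}.
\end{equation}
Fix $z$ with $\ell>0$. We have $\Psi'=-FP/P_0$, where $P_0$ is the period of the orbit of $W_0$ with the same action and label. By \eqref{eq:dlambda}, that orbit has amplitude comparable to $A$. Its energy is $-\log(ZF)$, whose time derivative is $O(\min(A,1))$ by \eqref{eq:dtF}. Hence $|\pt_tP_0|\lesssim A^{-1}$, and $|\pt_t\Psi'|\lesssim(1+A^{-1})F$.

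Since $|\varphi-\av\varphi|\lesssim\min(A,1)\|\varphi\|_{C^1}$, it follows from \eqref{eq:lip} that $t\mapsto\Psi'(\varphi-\av\varphi)$ has pointwise Lipschitz constant at most $C\|\varphi\|_{C^1}F$. This remains true where $A=0$, because the product is $O(A\|\varphi\|_{C^1}F)$. Integrating in $\xi$ gives \eqref{eq:Nlip}.

\emph{Step 3: the corrector.} Differentiating the Poisson equation and using \eqref{eq:dtF}, we find $-\Delta\psi+\mc N_t\psi=\div j$. Thus $u:=\psi(\tilde t)-\psi(t)$ solves
\[
-\Delta u+\mc N_{\tilde t}\,u=\div\big(j(\tilde t)-j(t)\big)-(\mc N_{\tilde t}-\mc N_t)\psi(t).
\]
The current $j$ is Lipschitz and compactly supported. Testing with $u$ gives $\|u\|_6\lesssim\|\na u\|_2\lesssim|\tilde t-t|$. As $j$ is a radial vector field, $\na G*\div j=-j$, and so $\|\na u\|_\infty\lesssim|\tilde t-t|+\|u\|_\infty$. The inequality $\|u\|_\infty\le\eta\|\na u\|_\infty+C_\eta\|u\|_6$ now yields $\|u\|_{C^1}\lesssim|\tilde t-t|$.

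We set $\chi(t,z):=\chi[\psi(t)](t,z)$. The map $\varphi\mapsto\chi[\varphi]$ is linear and bounded in the supremum norm, so the conclusion follows from Lemma~\ref{lem:orbit} and \eqref{eq:cohom}.
\end{proof}

\subsection{Case II: a Poincar\'e Inequality on Energy Shells}

In this subsection $t$ is fixed, and all constants are uniform in $t$. We use the notation \eqref{eq:Rw} and set $\mc O_\lambda:=\{W<\lambda\}$. Then $\av\varphi=\int\varphi w\di x/\int w\di x$.

\begin{lem}\label{lem:poincare}
We have $\int_{\mc O_\lambda}w^{-1}\di x\lesssim R^2$. For every $\Theta\in W^{1,1}_{\rm loc}(\mc O_\lambda)$ there is a constant $\bar\Theta$ such that
\[
\int_{\mc O_\lambda}\frac{|\Theta-\bar\Theta|}w\di x\lesssim\frac1R\int_{\mc O_\lambda}|\na\Theta|\,w\di x .
\]
\end{lem}

\begin{proof}
Let $\gamma_\tau$ be the flow of $-\na W$. It maps $\mc O_\lambda$ into itself for $\tau\ge0$, and its Jacobian is comparable to $1$ for bounded $\tau$. By \eqref{eq:quad}, there is a ball $B$ centred at $x_t$, of radius comparable to $R$, on which $w^2\ge R^2/2$. Also $W-\min W$ decays exponentially along the flow. Hence there is $\tau_1\lesssim1$ such that $\gamma_\tau(\mc O_\lambda)\subset B$ for all $\tau\ge\tau_1$.

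We claim that, for $y\in\mc O_\lambda$,
\[
I(y):=\int_0^{\tau_1+1}\big(w^{-1}\mathbf 1_{\mc O_\lambda}\big)(\gamma_{-\tau}y)\di\tau\lesssim\frac{w(y)}{R^2}.
\]
Along the backward flow, $w^2$ decreases at speed $|\na W|^2$. This speed is at least $cR^2$ once $w^2\le R^2/2$, so those times contribute at most $CR^{-2}\int_0^{w(y)^2}u^{-1/2}\di u$. The other times contribute at most $C/R$, and they occur only if $w(y)\gtrsim R$. This proves the claim.

Changing variables by $\gamma_\tau$ and averaging over $\tau\in[\tau_1,\tau_1+1]$ gives $\int_{\mc O_\lambda}w^{-1}\lesssim\int_BI\lesssim R^2$. Next, let $\bar\Theta$ be the mean of $\Theta$ on $B$. For the same values of $\tau$ and almost every $x\in\mc O_\lambda$,
\[
|\Theta(x)-\bar\Theta|\le CR\int_0^{\tau_1+1}|\na\Theta(\gamma_{\tau'}x)|\di\tau'+|\Theta(\gamma_\tau x)-\bar\Theta| .
\]
We divide by $w(x)$, integrate in $x$ and average in $\tau$. The result is at most
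\[
CR\int_{\mc O_\lambda}|\na\Theta|\,I\di y+C\int_B|\Theta-\bar\Theta|\,I\di y .
\]
We conclude with the bound on $I$ and the usual Poincar\'e inequality on $B$.
\end{proof}

\begin{prop}\label{prop:II}
In Case II, for almost every $t$,
\begin{equation}\label{eq:log}
|\pt_\lambda\av\psi|\lesssim\log\Big(e+\frac1{\lambda-\min W}\Big).
\end{equation}
Let $K$ be a function and $D$ a vector field on $\RR^6$, with $(1+|z|)K\in L^1$ and $D\in L^1$. Suppose that $\Pi K=K$, $\Pi D=D$ and $\mc TK=\div_\xi D$ in distributions. Then
\begin{equation}\label{eq:dual}
\Big|\int(\psi-\av\psi)\,K\di z\Big|\lesssim\|D\|_1 .
\end{equation}
\end{prop}

\begin{proof}
For continuous $\varphi$, Lemma~\ref{lem:poincare} gives
\begin{equation}\label{eq:davg}
\pt_\lambda\av\varphi=\frac{\int_{\mc O_\lambda}(\varphi-\av\varphi)\,w^{-1}\di x}{2\int w\di x},\qquad|\pt_\lambda\av\varphi|\lesssim R^{-2}\osc_{\mc O_\lambda}\varphi .
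\end{equation}
Since $\psi$ is bounded, this proves \eqref{eq:log} for $R\ge1$. For $R<1$, note that $\av{\na W}=0$, and take
\[
\varphi=\psi-\na W\cdot\big(\na^2W(x_t)\big)^{-1}\na\psi(x_t).
\]
The inverse matrix is bounded by \eqref{eq:well}. The gradient of $\varphi$ vanishes at $x_t$, and it is log-Lipschitz by Proposition~\ref{prop:wp} and Lemma~\ref{lem:time}. Thus $\osc_{\mc O_\lambda}\varphi\lesssim R^2\log(e+1/R)$, and \eqref{eq:log} follows.

We now regard $K$ and $D$ as functions of $(x,\lambda)$ on $\Sigma:=\{\lambda>W(x)\}$. For such functions $\di z=4\pi\sqrt2\,w\di x\di\lambda$. Given $b\in C_c^\infty(\Sigma;\RR^3)$, the test function $\chi=|\xi|^{-3}\xi\cdot b(x,h)$ satisfies
\[
\Pi\mc T\chi=\frac{\div_xb}{3|\xi|},\qquad\Pi\na_\xi\chi=\frac{\pt_\lambda b}{3|\xi|}.
\]
The equation for $K$ therefore gives $\iint K\div_xb\di x\di\lambda=\iint D\cdot\pt_\lambda b\di x\di\lambda$. We apply this to $b=\int_{-\infty}^\lambda b_0\di\lambda'$ with $b_0\in C_c^\infty(\Sigma;\RR^3)$, using a cut-off at large $\lambda$ which is then removed. This shows that
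\[
\Theta(x,\lambda):=\int_\lambda^\infty K(x,\lambda')\di\lambda'\qquad\text{satisfies}\qquad\na_x\Theta=-D\quad\text{in }\Sigma .
\]

Let $m:=(\psi-\av\psi)w$, which vanishes at $\lambda=W(x)$. Since $\na\psi$ is bounded, \eqref{eq:davg} gives $|\pt_\lambda m|\lesssim R/w$ and $\int_{\mc O_\lambda}\pt_\lambda m\di x=0$. Fubini's theorem applies because $(1+|z|)K\in L^1$. Together with Lemma~\ref{lem:poincare}, it yields
\[
\Big|\iint_\Sigma Km\Big|=\Big|\iint_\Sigma\big(\Theta-\bar\Theta(\lambda)\big)\pt_\lambda m\Big|\lesssim\iint_\Sigma|D|\,w .
\]
This is \eqref{eq:dual}.
\end{proof}

\section{Convergence}\label{sec:conv}

Let $(f^\ep,F^\ep)$ be an admissible solution. We write $\delta f=f^\ep-f$, and similarly for the other quantities. Let $V(t):=V_0+\int_0^t\|E\|_\infty\di s$, with $V_0$ chosen so that $f(t)$ is supported in $\{|v|\le V(t)\}$. The modulated energy is
\[
Q:=Q_1+\|\delta f\|_{3/2}^2,\qquad Q_1:=\frac1\beta\int h\,\delta F\di z+\frac12\|\delta E\|_2^2+\frac12\int(|v|-V)_+^2f^\ep\di x\di v .
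\]
All its terms are non-negative, by Lemma~\ref{lem:bath}. By \eqref{eq:adm}, $Q\lesssim1$ and $\|U^\ep\|_\infty\lesssim1$.

\begin{lem}[Coercivity]\label{lem:coercive}
On $[0,T]$,
\begin{gather}
\|(1+|\xi|)\delta F\|_1+\Big\|\int|\delta F|\di\xi\Big\|_{3/2}+\Big\|\int|\delta f|\di v\Big\|_{3/2}+\|\delta E\|_3\lesssim\sqrt Q,\label{eq:coer}\\
\|\delta f(t)\|_1+\|\delta f(t)\|_{3/2}\lesssim\int_0^t\sqrt Q\di s .\label{eq:ion}
\end{gather}
\end{lem}

\begin{proof}
By Lemma~\ref{lem:dos}, $C\lambda+\log\Psi$ is non-decreasing in $\lambda$ for large $C$. Also $S[F^\ep]\le S[F_0]=S[F]$, by \eqref{eq:entropy}. Lemma~\ref{lem:bath} therefore gives
\begin{equation}\label{eq:relent}
\int\Big(F^\ep\log\frac{F^\ep}F-F^\ep+F\Big)\di z\le-\int\delta F\,\log F\di z\le C\int h\,\delta F\di z\lesssim Q .
\end{equation}
The integrand on the left is at least $|\delta F|^2/(2F+2F^\ep)$. The first bound in \eqref{eq:coer} follows by Cauchy-Schwarz and the energy inequality.

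Let $C$ be the constant in \eqref{eq:bounds}, and let $\mc B:=\{F^\ep\ge Ce^{2-|\xi|^2/4-H}\}$. Outside $\mc B$, the integral of $F+F^\ep$ in $\xi$ is $O(e^{-H})$. By Cauchy-Schwarz, this region contributes $O(\sqrt Q)$ to the second term in \eqref{eq:coer}. On $\mc B$ we have $|\delta F|\le F^\ep$, and the integrand in \eqref{eq:relent} is at least $(1+|\xi|^2/4)F^\ep$. By \eqref{eq:interp}, this region contributes at most $CQ^{2/3}\lesssim\sqrt Q$.

For the ions, the region $|v|\le V+1$ contributes at most $C\|\delta f\|_{3/2}$. Its complement contributes at most $CQ^{2/3}$, again by \eqref{eq:interp}. The bound on $\|\delta E\|_3$ now follows from the Hardy-Littlewood-Sobolev inequality.

Finally,
\[
(\pt_t+v\cdot\na_x+E^\ep\cdot\na_v)\,\delta f=-\delta E\cdot\na_vf .
\]
Since $\delta f$ is bounded and $E^\ep\in L^\infty_tW^{1,5/3}_{\rm loc}$, this equation can be renormalised \cite{DL}. The fluxes $|v||\delta f|$ and $|E^\ep||\delta f|$ are integrable, so $\|\delta f(t)\|_p\le\int_0^t\|\delta E\cdot\na_vf\|_p\di s$ for $p=1$ and $p=3/2$. As $f$ is Lipschitz with compact support, this gives \eqref{eq:ion}.
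\end{proof}

The next lemma isolates the part of the error that is driven by the fast dynamics. Set
\[
K^\ep:=\delta F+\beta\Psi'\,\delta U,\qquad D^\ep:=\beta\,\delta F\,\delta E .
\]
By \eqref{eq:coer} and $\|\delta U\|_6\lesssim\|\delta E\|_2$,
\begin{equation}\label{eq:KD}
\|K^\ep\|_1\lesssim\sqrt Q,\qquad\|D^\ep\|_1\lesssim Q .
\end{equation}

\begin{lem}[Modulated energy inequality]\label{lem:mod}
For all $t\in[0,T]$,
\begin{equation}\label{eq:mod}
Q(t)\le C\int_0^tQ\di s+\int_0^t\!\!\int\av\psi\,\delta F\di z\di s+\int_0^t\!\!\int(\psi-\av\psi)\,K^\ep\di z\di s .
\end{equation}
Moreover, in the sense of distributions,
\begin{equation}\label{eq:fast}
\ep\pt_tF^\ep+\mc TK^\ep=\div_\xi D^\ep+\nu(\Pi F^\ep-F^\ep).
\end{equation}
\end{lem}

\begin{proof}
Let $\zeta(t,v):=\frac12|v|^2-\frac12(|v|-V(t))_+^2$, so that $|\na_v\zeta|\le V$. By \eqref{eq:adm} and Lemma~\ref{lem:energy}, $\mc E[f^\ep,F^\ep]\le\mc E[f,F]$ at all times. In view of \eqref{eq:expand}, this reads
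\[
Q_1\le-\int(\zeta+U)\,\delta f\di x\di v .
\]
The right hand side vanishes at $t=0$. Using $\zeta+U$ as a test function in the two ion equations, we find
\[
\frac{\di}{\di t}\int(\zeta+U)\,\delta f=\int\big(\pt_t\zeta+E\cdot(\na_v\zeta-v)\big)\delta f+\int\pt_tU\,\delta\rho+\int\delta E\cdot j+\int\delta E\cdot\na_v\zeta\,\delta f .
\]
The first integrand is supported in $\{|v|>V\}$, where $\delta f=f^\ep$. It is non-negative there, because $V'=\|E\|_\infty$. The last integral is $O(Q)$ by \eqref{eq:coer}.

For the two middle terms, we use $\int\delta E\cdot j=-\int\delta U\,\pt_t\rho$ and the symmetry of the Coulomb kernel,
\[
\int\pt_tU\,(\delta\rho-\delta n)\di x=\int\delta U\,\pt_t(\rho-n)\di x .
\]
Together with \eqref{eq:dtF}, these give
\[
-\int\pt_tU\,\delta\rho-\int\delta E\cdot j=\int\psi\,\delta F+\int\delta U\,\pt_tF=\int\av\psi\,\delta F+\int(\psi-\av\psi)\,K^\ep .
\]
Integrating in time and adding the square of \eqref{eq:ion}, we obtain \eqref{eq:mod}.

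The electron equation can be written as
\[
\ep\pt_tF^\ep+\mc TF^\ep+\beta\div_\xi(F^\ep\na\delta U)=\nu(\Pi F^\ep-F^\ep).
\]
Both $F$ and $\Psi'$ are invariant under the flow of $\mc T$. In Case I the vector $\na\delta U$ is parallel to $x$, so differentiation in $\xi$ in this direction leaves $\ell$ fixed. In both cases, therefore,
\[
\mc TF=0,\qquad\div_\xi(F\na\delta U)=\Psi'\,\xi\cdot\na\delta U=\mc T(\Psi'\delta U).
\]
This proves \eqref{eq:fast}.
\end{proof}

\begin{prop}\label{prop:conv}
We have $\sup_{[0,T]}Q\lesssim\ep^2$ in Case I, and $\sup_{[0,T]}Q\to0$ as $\ep\to0$ in Case II.
\end{prop}

\begin{proof}
\emph{Case I.} By Proposition~\ref{prop:I}, $C\lambda-\av\psi$ is non-decreasing in $\lambda$ for large $C$. Lemma~\ref{lem:bath} gives
\[
\int\av\psi\,\delta F\di z\le C\int h\,\delta F\di z\lesssim Q .
\]
Let $\chi$ be the corrector from Proposition~\ref{prop:I}. It is bounded and Lipschitz, and $(1+|z|)K^\ep$ and $D^\ep$ are integrable, so it can be used as a test function in \eqref{eq:fast}. By \eqref{eq:dtF},
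\[
\int\chi\,\pt_tF\di z=\frac\beta2\int\Psi'\,\mc T(\chi^2)\di z=0 .
\]
Consequently
\[
\int_0^t\!\!\int(\psi-\av\psi)\,K^\ep=\ep\int\chi\,\delta F(t)-\ep\int_0^t\!\!\int\pt_t\chi\,\delta F+\int_0^t\!\!\int D^\ep\cdot\na_\xi\chi .
\]
Inserting this in \eqref{eq:mod} and using \eqref{eq:coer} and \eqref{eq:KD}, we obtain
\[
Q(t)\lesssim\ep\sqrt{Q(t)}+\int_0^t\big(Q+\ep\sqrt Q\big)\di s .
\]
Young's inequality and Gronwall's lemma give $Q\lesssim\ep^2$.

\emph{Case II.} Let $\omega(s):=s\log(e+1/s)$. For $\eta>0$, consider $\av\psi(\max\{\lambda,\min W+\eta\})$. By \eqref{eq:log}, this function of $\lambda$ has Lipschitz constant at most $C\log(e+1/\eta)$, and it differs from $\av\psi$ by at most $C\omega(\eta)$. Applying Lemma~\ref{lem:bath} as above and letting $\eta\downarrow Q$, we find
\begin{equation}\label{eq:omega}
\int\av\psi\,\delta F\di z\le C\omega(Q).
\end{equation}

Take any sequence $\ep\to0$. The functions $K^\ep$ are bounded in $L^\infty$, with $(1+|z|^2)K^\ep$ bounded in $L^\infty_tL^1_z$, and $D^\ep$ is bounded in $L^2_{\rm loc}$. Along a subsequence they have weak limits $K$ and $D$. Let $\bar Q(t)$ be the upper limit of $Q(t)$ along this subsequence. By \eqref{eq:KD}, weak lower semicontinuity and Fatou's lemma, $\|D(t)\|_1\lesssim\bar Q(t)$ for almost every $t$.

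By \eqref{eq:adm}, the norms of $F^\ep-\Pi F^\ep$ and $\nu(F^\ep-\Pi F^\ep)$ in $L^2_{t,z}$ are $O(\sqrt{\ep/\nu})$ and $O(\sqrt{\ep\nu})$, and both tend to zero. Since $F$ and $\Psi'$ are invariant under $\Pi$, and $\delta E$ is independent of $\xi$ and bounded in $L^2_{t,x}$, we deduce that $\Pi K=K$ and $\Pi D=D$. Passing to the limit in \eqref{eq:fast} gives $\mc TK=\div_\xi D$ for almost every $t$.

We can now let $\ep\to0$ in \eqref{eq:mod}, using \eqref{eq:omega} for the second term and \eqref{eq:dual} for the third. This gives
\[
\bar Q(t)\lesssim\int_0^t\omega(\bar Q)\di s ,
\]
so $\bar Q\equiv0$ by Osgood's lemma. Finally, \eqref{eq:mod}, \eqref{eq:coer} and \eqref{eq:KD} imply $\sup_{[0,T]}Q\lesssim\int_0^T\sqrt Q\di s$, which tends to zero by dominated convergence. As the original sequence was arbitrary, the proof is complete.
\end{proof}

\section{Failure of the Maxwell-Boltzmann Law}\label{sec:fail}

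\begin{proof}[Proof of Theorem~\ref{thm:fail}]
In this proof $f,\rho,n,U,W$ refer to the solution of \eqref{eq:MB}, and $M=M_W$.

(i) Let $t\in\mc M$. Along a further subsequence, $F^\ep(t)$ converges weakly in $L^1$ to some $F^*\in\mc C$. By lower semicontinuity of the energy and \eqref{eq:entropy},
\begin{equation}\label{eq:two}
\mc E[f(t),F^*]\le\mc E[f_0,F_0],\qquad S[F^*]\le S[F_0].
\end{equation}
On the other hand, Lemma~\ref{lem:energy} and the entropic form of \eqref{eq:expand} give
\[
\mc E[f(t),F^*]+\beta^{-1}S[F^*]\ge\mc E[f_0,F_0]+\beta^{-1}S[F_0]+\beta^{-1}\int F^*\log\frac{F^*}{M(t)}\di z .
\]
Hence $F^*=M(t)$, and both inequalities in \eqref{eq:two} are equalities. By \eqref{eq:entropy}, $\int(M(t)-k)_+=\int(F_0-k)_+$ for all $k$, so $M(t)$ and $F_0$ have the same $L^p$ norms.

Since $M=(2\pi)^{-3/2}e^{-|\xi|^2/2}n$, it follows that $\int n(t)^p=\int n_0^p$ for every integer $p\ge1$. Thus the law of $n(t)$ under the measure $n(t)\di x$, which has compact support, has the same moments as at time zero. The two laws coincide, which proves (i).

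(ii) Let $\mc Lu:=\beta n_0\big(u-\int n_0u\big)$. This operator is symmetric and non-negative. By the Lax-Milgram theorem there is a unique $\phi\in\dot H^1(\RR^3)$ such that
\begin{equation}\label{eq:phi}
-\Delta\phi+\mc L\phi=\mc L\log n_0 .
\end{equation}
By elliptic regularity, $\phi$ is bounded and $C^1$.

Let $u=U(t)-U_0$. Proposition~\ref{prop:wp} and Lemma~\ref{lem:sup} give $\|u\|_\infty\lesssim t$. Expanding the exponential, we find
\[
n(t)-n_0=\mc Lu+O(t^2n_0),\qquad-\Delta u+\mc Lu=\rho(t)-\rho_0+O(t^2n_0).
\]
Therefore
\begin{align*}
\int n(t)\log n(t)-\int n_0\log n_0&=\int u\,\mc L\log n_0+O(t^2)=\int\phi\,(\rho(t)-\rho_0)+O(t^2)\\
&=t\int v\cdot\na\phi\,f_0\di x\di v+o(t).
\end{align*}
Under \eqref{eq:generic}, this is non-zero for all small $t>0$. By (i), such times do not belong to $\mc M$.

If $\phi$ is constant on a ball, then so is $n_0$, by \eqref{eq:phi}. Under the stated assumption on $n_0$, there is therefore $b\in C_c^\infty(\RR^3;\RR^3)$ with $\int\rho_0\,b\cdot\na\phi\ne0$. The data $f_0(x,v-sb(x))$ all have density $\rho_0$, and they satisfy \eqref{eq:generic} for all but one value of $s$. Hence the open condition \eqref{eq:generic} is also dense.

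(iii) By uniqueness, the solution is spherically symmetric. The estimate \eqref{eq:subharm} holds for \eqref{eq:MB} too, so $n(t)$ is radially decreasing for all $t\ge0$. If $t\in\mc M$, then (i) forces $n(t)=n_0$. Thus $U(t)-U_0$ is constant, and the Poisson equation gives $\rho(t)=\rho_0$.
\end{proof}

\appendix
\section{Existence of Admissible Solutions}\label{app}

We check that the construction of Arsenev \cite{Arsenev} and Horst and Hunze \cite{HH} gives \eqref{eq:adm}. Fix $\ep>0$ and $\nu\ge0$, and replace $G$ by $\theta_m*\theta_m*G$, where $(\theta_m)$ is a sequence of radial mollifiers. The regularised system has a Lipschitz force and a bounded collision operator. It therefore has a unique global solution, which conserves the masses and the regularised energy.

Transport preserves the integrals $\int(F-k)_+\di z$, and by Jensen's inequality scattering does not increase them. Since $\Pi$ is an orthogonal projection,
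\[
\ep\frac{\di}{\di t}\|F\|_2^2=-2\nu\|F-\Pi F\|_2^2 .
\]
In Case I the solution is symmetric by uniqueness. The force is then central, so the electron flow preserves $\ell$ and $\mu_\ell$. Thus $F(t)\in\mc C$ in both cases.

As $m\to\infty$, the distribution functions are bounded, tight and weakly equicontinuous on bounded time intervals. By \eqref{eq:interp}, the fields are compact in $C_tL^2_{\rm loc}$. A subsequence therefore converges to a solution of \eqref{eq:VP}, weakly in $L^1$ at every time. The inequalities in \eqref{eq:adm} pass to the limit by lower semicontinuity, and $\mc C$ is weakly closed because it is convex and closed.

\begin{thebibliography}{99}

\bibitem{AKN}
V.~I. Arnold, V.~V. Kozlov, and A.~I. Neishtadt.
\newblock {\em Mathematical Aspects of Classical and Celestial Mechanics}.
\newblock Springer, third edition, 2006.

\bibitem{Arsenev}
A.~A. Arsenev.
\newblock Global existence of a weak solution of Vlasov's system of equations.
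\newblock {\em USSR Comput. Math. Math. Phys.}, 15:131--143, 1975.

\bibitem{BGNS}
C.~Bardos, F.~Golse, T.~T. Nguyen, and R.~Sentis.
\newblock The Maxwell-Boltzmann approximation for ion kinetic modeling.
\newblock {\em Phys. D}, 376/377:94--107, 2018.

\bibitem{BH}
I.~B. Bernstein and T.~Holstein.
\newblock Electron energy distributions in stationary discharges.
\newblock {\em Phys. Rev.}, 94:1475--1482, 1954.

\bibitem{Bouchut}
F.~Bouchut.
\newblock Global weak solution of the Vlasov-Poisson system for small electrons mass.
\newblock {\em Comm. Partial Differential Equations}, 16:1337--1365, 1991.

\bibitem{BD}
F.~Bouchut and J.~Dolbeault.
\newblock On long time asymptotics of the Vlasov-Fokker-Planck equation and of the Vlasov-Poisson-Fokker-Planck system with Coulombic and Newtonian potentials.
\newblock {\em Differential Integral Equations}, 8:487--514, 1995.

\bibitem{Brenier}
Y.~Brenier.
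\newblock Convergence of the Vlasov-Poisson system to the incompressible Euler equations.
\newblock {\em Comm. Partial Differential Equations}, 25:737--754, 2000.

\bibitem{DL}
R.~J. DiPerna and P.-L. Lions.
\newblock Ordinary differential equations, transport theory and Sobolev spaces.
\newblock {\em Invent. Math.}, 98:511--547, 1989.

\bibitem{FG}
P.~Flynn and Y.~Guo.
\newblock The massless electron limit of the Vlasov-Poisson-Landau system.
\newblock {\em Comm. Math. Phys.}, 405, 2024. arXiv:2301.00919.

\bibitem{Gardner}
C.~S. Gardner.
\newblock Bound on the energy available from a plasma.
\newblock {\em Phys. Fluids}, 6:839--840, 1963.

\bibitem{GPI}
M.~Griffin-Pickering and M.~Iacobelli.
\newblock Global strong solutions in $\RR^3$ for ionic Vlasov-Poisson systems.
\newblock {\em Kinet. Relat. Models}, 14:571--597, 2021.

\bibitem{GPI-torus}
M.~Griffin-Pickering and M.~Iacobelli.
\newblock Global well-posedness for the Vlasov-Poisson system with massless electrons in the 3-dimensional torus.
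\newblock {\em Comm. Partial Differential Equations}, 46:1892--1939, 2021.

\bibitem{Gurevich}
A.~V. Gurevich.
\newblock Distribution of captured particles in a potential well in the absence of collisions.
\newblock {\em Soviet Phys. JETP}, 26:575--580, 1968.

\bibitem{HKI}
D.~Han-Kwan and M.~Iacobelli.
\newblock The quasineutral limit of the Vlasov-Poisson equation in Wasserstein metric.
\newblock {\em Commun. Math. Sci.}, 15:481--509, 2017.

\bibitem{Herda}
M.~Herda.
\newblock On massless electron limit for a multispecies kinetic system with external magnetic field.
\newblock {\em J. Differential Equations}, 260:7861--7891, 2016.

\bibitem{HH}
E.~Horst and R.~Hunze.
\newblock Weak solutions of the initial value problem for the unmodified non-linear Vlasov equation.
\newblock {\em Math. Methods Appl. Sci.}, 6:262--279, 1984.

\bibitem{Kasuga}
T.~Kasuga.
\newblock On the adiabatic theorem for the Hamiltonian system of differential equations in the classical mechanics, I.
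\newblock {\em Proc. Japan Acad.}, 37:366--371, 1961.

\bibitem{LMR1}
M.~Lemou, F.~M\'ehats, and P.~Rapha\"el.
\newblock A new variational approach to the stability of gravitational systems.
\newblock {\em Comm. Math. Phys.}, 302:161--224, 2011.

\bibitem{LMR2}
M.~Lemou, F.~M\'ehats, and P.~Rapha\"el.
\newblock Orbital stability of spherical galactic models.
\newblock {\em Invent. Math.}, 187:145--194, 2012.

\bibitem{LP}
P.-L. Lions and B.~Perthame.
\newblock Propagation of moments and regularity for the 3-dimensional Vlasov-Poisson system.
\newblock {\em Invent. Math.}, 105:415--430, 1991.

\bibitem{Loeper}
G.~Loeper.
\newblock Uniqueness of the solution to the Vlasov-Poisson system with bounded density.
\newblock {\em J. Math. Pures Appl. (9)}, 86:68--79, 2006.

\bibitem{Peano}
F.~Peano, G.~Coppa, F.~Peinetti, R.~Mulas, and L.~O. Silva.
\newblock Ergodic model for the expansion of spherical nanoplasmas.
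\newblock {\em Phys. Rev. E}, 75:066403, 2007.

\bibitem{Young}
P.~Young.
\newblock Numerical models of star clusters with a central black hole. I. Adiabatic models.
\newblock {\em Astrophys. J.}, 242:1232--1237, 1980.

\end{thebibliography}
\end{document}
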